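\documentclass[reqno]{amsart}
\usepackage{amssymb,esint}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\la}{\lessapprox}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bw}{\mathbf w}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Non-unique ergodicity up to the critical regularity]
{Non-unique ergodicity for the 3D Navier--Stokes equations up to the critical regularity}
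\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three dimensional Navier--Stokes equations on the torus, with an arbitrary
additive noise of trace class, have uncountably many ergodic stationary solutions whose
trajectories lie in $C(\R;H^\vartheta)\cap C^{\vartheta/2}_{\rm loc}(\R;L^2)$ for all
$\vartheta<1/2$ at once. Their dyadic blocks decay at the critical rate $2^{-j/2}$ up to a factor
$\exp(j^\kappa)$, for every $\kappa>1/2$, and their mean flows approximate every solenoidal field
of mean zero in $L^1$. The exponent is sharp: stationary solutions in $C(\R;H^{1/2})$ have mean
energy bounded in terms of the noise, and vanish if there is no noise. The solutions are built from
a hierarchy of travelling vortex rings. Each ring is sustained by a feedback force, and this force
is exerted by smaller rings placed at random.
\end{abstract}

\maketitle
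\tableofcontents

\section{Introduction}

\subsection{Motivation}
Statistical theories of turbulence assume that a stirred fluid settles into an equilibrium, which
can be observed through time averages. A standard model for testing this assumption is the system
\begin{equation}\label{ns}
\mathrm du+\dv(u\otimes u)\dd t+\nabla\Pi\dd t=\nu\Delta u\dd t+\mathrm dB,\qquad \dv u=0,
\end{equation}
on the torus $\T^3$. Here $\nu>0$, and $B$ is a $GG^*$-Wiener process with values in the space
$L^2_\sigma$ of solenoidal fields of mean zero. We only assume $\Tr(GG^*)<\infty$, and $G=0$ is
allowed.

Stationary solutions of \eqref{ns} were constructed by Flandoli and Gatarek \cite{FG}. For suitable
non-degenerate noise, a Markov selection has only one invariant measure \cite{DD,FR}. Hofmanov\'a,
Zhu and Zhu \cite{HZZ} discovered that uniqueness fails among analytically weak solutions. Their
main theorem gives infinitely many ergodic stationary solutions in
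$C(\R;H^\vartheta)\cap C^\vartheta(\R;L^2)$ for some $\vartheta>0$, both for \eqref{ns} and, with
slightly smoother noise, for the Euler equations. Their scheme produces an exponent below
$10^{-12}$, whereas the scaling of \eqref{ns} points to $\vartheta=1/2$. Two questions arise.
\begin{enumerate}
\item[(i)] Up to which regularity does non-unique ergodicity persist?
\item[(ii)] Which mean flows can an ergodic solution of that regularity have?
\end{enumerate}
The closest results in the literature are the following.
\begin{itemize}
\item H\"older continuous stationary solutions were obtained for the stochastic Euler and
hypodissipative equations in \cite{LZ,KK}. For the stochastic Euler equations on the half line,
the Onsager exponent was reached in \cite{LLZ}. These schemes do not admit the full Laplacian.
\item For the deterministic Navier--Stokes equations, the convex integration schemes of
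\cite{BV,MZ,NW} give bounds that are uniform in time only slightly above $L^2$. For instance,
Nguyen and Wang \cite{NW} obtain $\nabla u\in C_tL^{q}$ with $q=6/5+5\cdot10^{-5}$. The sharp
result of \cite{CL} concerns norms integrated in time.
\item The non-unique Leray solutions of \cite{HWY,HQSZ,CIJP} are far more regular. They branch from
special singular data and satisfy the energy inequality, which for $G=0$ excludes nonzero
stationary solutions.
\end{itemize}

\subsection{Main results}
We use the framework of \cite{HZZ}. On $\mathcal T=C(\R;L^2_\sigma)^2$ consider the shifts
$S_t(u,B)=(u(\cdot+t),B(\cdot+t)-B(t))$. Let $\mathcal F_t$ be generated by $u(s)$ and
$B(s)-B(s')$ for $s,s'\le t$.

\begin{definition}
A \emph{stationary solution} is a shift invariant law on $\mathcal T$ under which \eqref{ns} holds
in the sense of distributions, and $B$ is a $GG^*$-Wiener process whose increments after any time
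$t$ are independent of $\mathcal F_t$. It is \emph{ergodic} if every shift invariant Borel set has
probability $0$ or $1$.
\end{definition}

Let $\Delta_j$, $j\ge0$, be the Littlewood--Paley blocks. Denote by $\mathcal E$ the set of ergodic
stationary solutions such that
\begin{equation}\label{crit}
\E\Big[\sup_{0\le t\le1}\ \sup_{j\ge0}\ 2^{j/2}e^{-j^\kappa}\|\Delta_ju(t)\|_{L^2}\Big]^n<\infty
\qquad\text{for all }\kappa>\tfrac12,\ n\ge1 .
\end{equation}

\begin{theorem}\label{main}
Let $\nu>0$ and $\Tr(GG^*)<\infty$.
\begin{enumerate}
\item The set $\mathcal E$ is uncountable.
\item For every $\bar u\in L^2_\sigma$ and $\epsilon>0$, some solution in $\mathcal E$ satisfies
$\|\E u(0)-\bar u\|_{L^1}\le\epsilon$.
\item Every solution in $\mathcal E$ belongs almost surely to
$C(\R;H^\vartheta)\cap C^{\vartheta/2}_{\rm loc}(\R;L^2)$ for all $\vartheta\in(0,1/2)$. On bounded
intervals these norms have moments of all orders.
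\end{enumerate}
\end{theorem}

The range of $\vartheta$ cannot be enlarged. The next statement rests on the classical uniqueness
theory in $C_tL^3$, see \cite{Mo,LM}.

\begin{theorem}\label{rigid}
Every stationary solution with trajectories in $C(\R;L^3)$, in particular in $C(\R;H^{1/2})$,
satisfies $\E\|u(0)\|_{L^2}^2\le\Tr(GG^*)/(2\nu)$.
\end{theorem}

Thus, for every noise, the mean flows of ergodic solutions in $C(\R;H^\vartheta)$ are dense in the
above sense if and only if $\vartheta<1/2$. For $G=0$, a nonzero stationary solution in this class
exists if and only if $\vartheta<1/2$.

Theorem \ref{main} improves the Navier--Stokes part of the main theorem of \cite{HZZ}, under the same
hypothesis on the noise. As there, the solutions are probabilistically weak and are not claimed to
be Leray solutions. Viscosity is essential in our proof, so we obtain nothing for the Euler
equations. We do not know whether the factor $e^{-j^\kappa}$ in \eqref{crit} can be removed. For
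$G\ne0$, Theorem \ref{rigid} does not assert uniqueness.

Let us describe the construction. A vortex ring of radius $r$ and Reynolds number $A$ travels a
distance $Ar$ in about one viscous time. It is damped by viscosity and may be unstable, so we keep it
on its course by a feedback force. A ring which accelerates and then decelerates moves momentum along
a segment. Hence this force can be exerted by a stream of rings of radius roughly $r/A$, flying one
at a time. Their segments are chosen at random, and they are just dense enough for viscosity to
average their wakes. The Reynolds number then grows only by a very small factor from one generation
to the next. Since at most one ring of each size is present at any time, the solution is almost
critical. A large excursion of the noise is handled by interrupting the hierarchy at a generation
which is small enough to tolerate it.

The use of a single travelling vortex to generate a stress is due to Bru\`e, Colombo and Kumar
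\cite{BCK}, and was carried over to the Navier--Stokes equations in \cite{NW}. Cascades in which each
scale lives for one viscous time appear in \cite{CP}. We also use random sampling in the manner of
Maurey \cite{Pi}, the impulse variable \cite{Os}, a ray formula of Bogovski\u\i\ type \cite{Bo}, and
an inequality for products of kernels from the theory of Kato class drifts \cite{Zh}. The passage to
stationary solutions by averaging on the path space follows \cite{HZZ}.

\subsection*{Organization of the paper}
Section \ref{s2} fixes the notation. Section \ref{s3} contains the construction. Theorem \ref{main}
is proved in Section \ref{s4} and Theorem \ref{rigid} in Section \ref{s5}. Appendix \ref{sA} recalls
the vortex ring, and Appendix \ref{sB} collects the kernel estimates.

\section{Notations}\label{s2}

\subsection{Function spaces}
We take $\T^3=(\R/2\pi\mathbb Z)^3$. Replacing $u$ by $\nu^{-1}u(t/\nu)$, we assume $\nu=1$. The
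Leray projection $\PP$ acts as the identity on constants. We write $a\odot b=a\otimes b+b\otimes a$
and $\|\cdot\|_m=\|\cdot\|_{L^m}$. For functions of space and time, $\|\cdot\|_m$ includes a supremum
over time. We write $a\lesssim b$ if $a\le Cb$ with an absolute constant $C$, and $a\simeq b$ if also
$b\lesssim a$. Throughout,
\[
p=\tfrac{11}2,\qquad\text{so that}\qquad 1-\tfrac3p=\tfrac5{11},\qquad
\tfrac12-\tfrac3{2p}=\tfrac5{22}.
\]
We also work on dilated tori $r^{-1}\T^3$. There $|x|$ is the distance to the origin, $D_R(x)$ is the
ball of radius $R$ around $x$, and $D_R=D_R(0)$. For $a>0$ we fix smooth weights with
\[
\omega_a(x)\simeq(a+|x|)^{-3},\qquad |\nabla^j\omega_a|\lesssim a^{-j}\omega_a\quad(j=1,2).
\]
Integrals over a segment are taken with respect to arc length $\mathcal H^1$.

\subsection{Probabilistic elements}
Set
\[
z_1(t)=\int_{-\infty}^te^{(t-s)\Delta}\dd B,\qquad
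z_2(t)=-\int_{-\infty}^te^{(t-s)\Delta}\PP\dv(z_1\otimes z_1)\dd s,
\]
and $z=z_1+z_2$, $\Xi=z\otimes z-z_1\otimes z_1$. The process $z_1$ lies in $L^2_{\rm loc}(\R;H^1)$
and in $C(\R;H^s)$ for all $s<1$, with all moments on bounded intervals \cite{DZ}. So it is
continuous in $L^q$ for all $q<6$, and $z_2$ is continuous in $L^q$ for all $q<\infty$. Hence
\[
N(t)=1+\|z(t)\|_p+\|\Xi(t)\|_p
\]
is continuous and stationary, and $\sup_{[0,1]}N$ has all moments. The field $u=z+v$ solves
\eqref{ns} with an additional force $f$ if and only if
\begin{equation}\label{veq}
\partial_tv-\Delta v+\PP\dv(v\otimes v+z\odot v+\Xi)=\PP f .
\end{equation}
A \emph{regular solution} of \eqref{veq} is a continuous divergence free mild solution. Let $f$ be
bounded. Since $p>3$, a regular solution with a given initial value exists locally, is unique, and
continues as long as it stays bounded.

Working \emph{in units $r$} means replacing $v,z,\Xi,f$ by $rv,rz,r^2\Xi,r^3f$, evaluated at
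$(r^2t,rx)$. Equation \eqref{veq} keeps its form on $r^{-1}\T^3$, and in these units
$\|z\|_p+\|\Xi\|_p\le r^{5/11}N$. The letter $N$ always refers to the original units.

The initial $\sigma$-field is enlarged by countably many independent uniform random variables,
independent of $B$. A rule for choosing a force is \emph{causal} if the force up to time $t$ is a
measurable function of the data, of these variables, and of $(z,\Xi)$ up to time $t$.

\section{A stochastic hierarchy of vortex rings}\label{s3}

For $0<r\le r_*$ put
\[
L=\log(1/r),\qquad K=L^{\log L}.
\]
We write $a\la b$ if $a\le L^Cb$ with an absolute constant $C$. The absolute constant $r_*$ is taken
so small that each of the finitely many factors $L^C$ below is at most $K^{1/100}$. A \emph{scale} is
a pair $(r,A)$ with
\[
r\le r_*,\qquad \exp(L^{1/3})\le A\le r^{-10/19}.
\]
In particular, any fixed power of $K$ is at most $A^{1/8}$. The \emph{child} of $(r,A)$ is
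\begin{equation}\label{child}
r'=\theta r,\qquad \theta=K^{-53}A^{-1},\qquad A'=8K^{57}A .
\end{equation}
It is again a scale, since $L'\le L+2\log A\le(1+\log A)^3$ and $8K^{57}\le A^{10/19}$. Also
$r'\ge r^2$, and so $K\le K'\la K$. Along successive children $(r_j,A_j)_{j\ge1}$ we have
$\log A_j\ge j$, hence $L_j\gtrsim j^2$, and therefore
\begin{equation}\label{growth}
\log A_j\le\log A_1+CL_j^{1/2}(\log L_j)^2 .
\end{equation}

A \emph{flight} of scale $(r,A)$ is described in units $r$. It consists of a segment
$\gamma=\{x_0+se:0\le s\le A\}$ with $|e|=1$, and of a profile
\[
P=P_0+a,\qquad P_0(s)=\max\big(\min(s,A-s),\sqrt{\min(s,A-s)}\big),
\]
where $a$ is $\frac12$-Lipschitz and $a(0)=a(A)=0$. Let $s(t)=0$ for $t\le1$. Then let
$\dot s=P(s)>0$ until $s$ reaches $A$, and keep $s$ constant afterwards. Since $P\ge P_0/2$, the end
point is reached at a time $\lesssim L$. Put
\[
T=L^2,\qquad U=\dot s,\qquad X=x_0+se,\qquad V(t,x)=U(t)H_e(x-X(t)),
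\]
where $H_e$ is the ring of Appendix \ref{sA}. Then $0\le U\le A$ and $|\dot U|\lesssim1+U$. With the
constant $c_0\neq0$ of that appendix, the \emph{impulse} of the flight is defined by
\[
\ip{I_\gamma}\phi=c_0\int_\gamma P\,\partial_e(e\cdot\phi).
\]
Integration by parts gives $|\ip{I_\gamma}\phi|\lesssim\int_\gamma\sup_{D_1(y)}|\phi|\dd y$.

The main iteration shows that a flight can be performed with a force which acts only $Q$ generations
further down. In it, $(z,\Xi)$ may be any continuous path in $L^p$ with $\dv z=0$.

\begin{proposition}\label{flight}
For every scale $(r,A)$ and every \emph{depth} $Q\ge0$ there is a causal rule with the following
properties. Work in units $r$. Let $\gamma$ be a flight, let $v_0$ be continuous and divergence free
with $\|v_0\|_\infty\le K^{-1}$, and let $N\le r^{-1/1000}$ during $[0,T]$. The rule gives a bounded
force $f$. The regular solutions $v$ and $\bar v$ with initial value $v_0$ and with forces $f$ and
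$0$ exist on $[0,T]$, and $\|\bar v\|_\infty\le2K^{-1}$. The \emph{wake} $W=v(T)-\bar v(T)$ satisfies
\begin{equation}\label{wake1}
|W|\le K^{1/4}E,\qquad E(x)=\int_\gamma(\omega_K+K^3\omega_{K^4})(x-y)\dd y .
\end{equation}
If $1\le\lambda\le1/r$, $\dv\phi=0$ and $|\nabla^j\phi|\le\lambda^{-j}\omega_\lambda(\cdot-x)$ for
$j=0,1,2$, then
\begin{equation}\label{wake2}
|\ip{W-I_\gamma}\phi|\le A^{1/8}\lambda^{-1}\int_\gamma\omega_\lambda(y-x)\dd y .
\end{equation}
Let $(r_j,A_j)_{j\ge0}$ be $(r,A)$ and its successive children. In the original units we have
$f=\dv\mathsf R$ and, for $1\le m\le\infty$,
\begin{equation}\label{size}
\|v-\bar v\|_m\le\sum_{j=0}^QA_j^2r_j^{3/m-1},\qquad \|\mathsf R\|_m\le A_Q^2r_Q^{3/m-2}.
\end{equation}
If $Q\ge1$, the rule consists in running flights of the child scale and of depth $Q-1$ on disjoint
open intervals within a compact subset of $(0,T)$, with $f=0$ otherwise. At every time when none of
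them is in progress, and always if $Q=0$, we have $\|v\|_\infty\le1/r'$ in the original units.
\end{proposition}

If the bound on $N$ holds only up to a time $t$, the conclusions hold up to that time. This follows
from causality, by freezing $(z,\Xi)$ at time $t$.

The next lemma replaces a force by flights. It is stated in units $r_0\in(r,1]$, in which the rings
have radius $\theta=r/r_0$. In these units a flight has length $\theta A$ and takes time
$\theta^2L^2$. Its profile is $\tilde P=\theta P(\cdot/\theta)=\tilde P_0+\tilde a$, where $\tilde a$
is again $\frac12$-Lipschitz, and
\begin{equation}\label{imp}
\ip{I_\gamma}\phi=c_0\theta\int_\gamma\tilde P\,\partial_e(e\cdot\phi).
\end{equation}
The right hand side of \eqref{wake2} acquires a factor $\theta^2$, for $\theta\le\lambda\le1/r_0$.

\begin{lemma}\label{volley}
Assume Proposition \ref{flight} for the scale $(r,A)$ and the depth $Q$. Work in units $r_0$, with
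$L,K$ belonging to $r$. Let $0<\tau\le1$, $F\ge1/\tau$, $R\ge\max(1,\theta A)$ and
\begin{equation}\label{h1}
\theta F\le K^{-50},\qquad \theta F\sqrt\tau\le A^{-1/4}.
\end{equation}
Let $b=V+c$ be a regular solution on $[0,\tau]$ with force $f$, where $V\in C([0,\tau];C^1)$ is
divergence free. Suppose that $N\le r^{-1/1000}$, that $|f|\le F\one_{[0,\tau/2]\times D_R}$, and that
\begin{equation}\label{h2}
\tau\|V\|_\infty\le1,\qquad
\tau\|\nabla V\|_\infty+\sqrt\tau\|c\|_\infty+\tau^{5/22}\|z\|_p\le K^{-1}.
\end{equation}
Cover $[0,\tau/2]$ by consecutive \emph{slots} $J$ of length $\theta^2L^2$, starting at $0$, with
right end points $t_J$. For each slot let the law of a random flight $\gamma_J\subset D_R$ be given,
where the empty flight is allowed. Suppose that, for smooth divergence free $\phi$,
\begin{equation}\label{h3}
\E\big[\theta\mathcal H^1|_{\gamma_J}\big]\le F|J|\dd x,\qquad
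\E\ip{I_{\gamma_J}}\phi=\int_J\ip f\phi\dd t .
\end{equation}
Then flights $\gamma_J$ can be selected, using only $V$, these laws and the auxiliary variables, such
that the following holds. Starting from $v(0)=b(0)$, they can be run in their slots, with no other
force. Let $\tilde v$ be the right continuous function which in each slot is the unforced solution
starting from the value of $v$ at the beginning of the slot, and which equals $v$ after the last
slot. Put $\zeta=\tilde v-b$, $\varepsilon=K^{-16}$ and $\rho=R^3\omega_R$. Then
\begin{gather}
\|\tilde v\|_\infty\le(\theta K)^{-1},\qquad
|\zeta|\le\varepsilon\rho+\theta^{-1}\one_{D_{4R}},\qquad
|\zeta(\tau)|\le\varepsilon\rho,\label{c1}\\
\fint_0^\tau\int_{D_1(x)}|\zeta|^2\lesssim\varepsilon^2\rho(x)^2,\qquad
\sum_J\theta\mathcal H^1(\gamma_J)\la F\tau R^3 .\label{c2}
\end{gather}
\end{lemma}

Proposition \ref{flight} is proved by induction on $Q$, and the step from $Q$ to $Q+1$ uses
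Lemma \ref{volley} at depth $Q$. Before turning to these proofs, we construct global approximate
solutions.

\begin{theorem}\label{global}
Let $v_*\in C^1_b(\R;C^2\cap L^2_\sigma)$ and $\epsilon>0$. For every $Q\ge1$ there is an adapted
solution $u^Q\in C([0,\infty);L^2_\sigma)$ of \eqref{ns} with an additional force $\dv\mathsf R^Q$
such that
\begin{equation}\label{track}
\E\int_t^{t+1}\|u^Q-z-v_*\|_1\dd s\le\epsilon\qquad(t\ge4).
\end{equation}
Moreover, for $\kappa\in(\frac12,1)$, $\alpha\in(0,\frac12]$ and $m=3/(1+\alpha)$,
\begin{equation}\label{unif}
\|u^Q(t)\|_m+\|\mathsf R^Q(t)\|_{m/2}\le Z(t)\exp\big(C_\kappa\alpha^{-\kappa/(1-\kappa)}\big),
\qquad \|\mathsf R^Q(t)\|_1\le Z(t)e^{-Q/2}.
\end{equation}
Here $Z$ is a stationary process which does not depend on $Q$, and $\sup_{[0,1]}Z$ has all moments.
\end{theorem}

\begin{proof}
Let $M_*$ be large, and at least twice the norm of $v_*$. We start from $v(0)=0$, concatenate
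\emph{blocks}, and set $u^Q=z+v$.

\emph{Step 1: one block.} A block has a parameter $M\ge M_*$ and starts from a state $v_0$ with
$\|v_0\|_\infty\le M$. Call its starting time $0$, and suppose for now that $N\le M$. In the original
units take
\[
\tau=M^{-20},\quad r_1=M^{-1000},\quad A_1=r_1^{-10/19},\quad \ell=r_1A_1,\quad F=M^{33}/\ell,
\quad R=10 .
\]
Then $D_R=\T^3$. Let $\beta$ increase linearly from $0$ to $1$ on $[\tau/4,\tau/2]$ and be constant
elsewhere. Put $f=\beta'e^{t\Delta}(v_*(0)-v_0)$. By Duhamel's formula, the regular solution with
this force satisfies
\[
\big\|b-e^{t\Delta}\big((1-\beta)v_0+\beta v_*(0)\big)\big\|_\infty\lesssim\tau^{5/22}M^2\le M^{-2}.
\]
Since $f$ has mean zero, $f=\dv\Sigma$ with $\Sigma$ symmetric and trace free, and
$\|\Sigma\|_{C^1}\lesssim\|f\|_{C^1}\lesssim M^{31}$. Conditions \eqref{h1} and \eqref{h2} hold with
$V=0$ and $\theta=r_1$, because $\theta F=M^{33}/A_1\le A_1^{-1/2}$.

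In the slot $J$, let the flight be nonempty with probability $(2\pi)^3F|J|/(\theta\ell)$. This is
$\la M^{33}r_1^{1/19}$, hence less than $1$. In that case let $x_0\in\T^3$ and $e\in\mathbb S^2$ be
independent and uniform, and put
\[
\tilde a(s)=-\frac{30\min(s,\ell-s)}{c_0F\ell}\ e\cdot\Sigma_J(x_0+se)e,\qquad
\Sigma_J=\fint_J\Sigma\dd t .
\]
The Lipschitz constant of $\tilde a$ is $\lesssim M^{-2}$. The profile $\tilde P_0$ contributes
nothing to the mean impulse, by translation invariance. We have
$\fint_{\mathbb S^2}(e\cdot\Sigma_Je)\,e\otimes e=\frac2{15}\Sigma_J$, and the mean of
$\min(s,\ell-s)$ is $\ell/4$. So \eqref{imp} gives \eqref{h3}.

We apply Lemma \ref{volley} with depth $Q-1$. Put $\epsilon_M=K_1^{-16}$, which decreases to $0$ more
slowly than any power of $M$. By \eqref{c1}, \eqref{c2} and \eqref{size} with $m=1$,
\begin{equation}\label{block}
\|v(\tau)-v_*(\tau)\|_\infty\lesssim\epsilon_M,\qquad
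\fint_0^\tau\|v-v_*\|_1\dd t\lesssim\epsilon_M+\|v_0-v_*(0)\|_\infty .
\end{equation}

\emph{Step 2: interruption.} We now drop the assumption on $N$. Let $(r_j,A_j)$ be the successive
children of $(r_1,A_1)$. Put $M_0=M$ and $M_j=r_j^{-1/1000}$. Let $N^*(t)$ be the supremum of $N$
since the start of the block, and let $j(t)\le Q$ be the number of nested flights in progress at time
$t$. We stop the block at the first time $\sigma$ at which
\[
N^*(\sigma)\ge M_{j(\sigma)}.
\]
The first such time is attained, since $j$ is lower semicontinuous.

A flight of level $i$ which starts at a time $s<\sigma$ has $j(s)=i-1$, so that $N^*(s)<M_{i-1}$. By
induction on $i$, the estimates for its parent are valid up to time $s$, and its initial value is
admissible. While it is in progress, the force is chosen by its own rule. Thus the procedure is well
defined up to $\sigma$.

Let $j=j(\sigma)$. We claim that $\|v(\sigma)\|_\infty\le1/r_{j+1}$. This is clear if $\sigma=0$. If
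a flight ends at $\sigma$, it has level $j+1$ and $N^*(\sigma)\le M_{j+1}$, so \eqref{wake1} applies.
Otherwise $N^*(\sigma)=M_j$, and the last assertion of Proposition \ref{flight} applies, or
\eqref{c1} if $j=0$. Since $1/r_{j+1}\le M_j^{2000}$, we may start the next block at time $\sigma$
with the parameter $N^*(\sigma)^{2000}\ge M^{2000}$. The first block, and every block which follows an
uninterrupted one, has the parameter $M_*$. This is allowed by \eqref{block}.

A chain of interrupted blocks, together with the block which follows it, has total length at most
$1$. Put $\mathcal N(t)=\sup_{[t-1,t]}N$. At every time $t$ we therefore have
\begin{equation}\label{Mbound}
N^*(t)\le\mathcal N(t),\qquad M\le M_*+\mathcal N(t)^{2000}.
\end{equation}
In particular the blocks do not accumulate, and $v$ is global. It is adapted because all rules are
causal.

\emph{Step 3: estimates.} Let $t$ be a time in a block before its interruption, and let $i\le j(t)$
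be the least index with $N^*(t)<M_i$. If $i=0$, then $\|\tilde v(t)\|_\infty\le M^{1000}$. If
$i\ge1$, the unforced solution $\bar v$ of the current flight of level $i$ is bounded by
$1/r_i\le M_{i-1}^{2000}\le N^*(t)^{2000}$. In both cases \eqref{size} gives
\[
\|v(t)\|_m\lesssim M^{1000}+\mathcal N(t)^{2000}+\sum_{j\ge1}A_j^2r_j^\alpha,\qquad
\|\mathsf R^Q(t)\|_{m/2}\le A_Q^2r_Q^{2\alpha}.
\]
By \eqref{growth}, $A_j^2\le C_\kappa M^{2000}\exp(L_j^\kappa)$. Moreover $L_j\ge j$ and
$2L_j^\kappa-\alpha L_j\le C_\kappa\alpha^{-\kappa/(1-\kappa)}$. Together with \eqref{Mbound}, this
proves \eqref{unif} with $Z=C(M_*+\mathcal N)^C$ and an absolute constant $C$.

If $N<M_*$ on $[t-4,t+2]$, no block which starts in $[t-4,t+1]$ is interrupted. Then every block
meeting $[t,t+1]$ follows an uninterrupted one, and \eqref{block} gives
$\int_t^{t+1}\|v-v_*\|_1\lesssim\epsilon_{M_*}$. The opposite event has probability $O(M_*^{-n})$ for
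every $n$. By \eqref{unif} and the Cauchy--Schwarz inequality, \eqref{track} holds for large $M_*$.
\end{proof}

\subsection{Proof of Lemma \ref{volley}}
Put $h=K^{-21}/F$. By \eqref{h1},
\begin{equation}\label{hh}
|J|\le h\le K^{-21}\tau,\qquad \theta\le Fh^2,\qquad \theta/h\le K^{-29}.
\end{equation}
We use the distance $d$ and the test functions $\phi_\bx$ of Lemma \ref{rep}. Points of
$[0,\tau]\times r_0^{-1}\T^3$ are written $\bx=(t,x)$ and $\by=(s,y)$, and $d$ without arguments means
$d(\bx,\by)$. The $d$-ball $\mathcal B_\lambda(\bx)$ has measure $\simeq\lambda^5$ for
$\lambda\le\sqrt\tau$. The flow of $V$ moves points by at most $1$, so it changes $\rho$ by at most a
constant factor.

\subsubsection{Choice of the flights}
Sample the $\gamma_J$ independently, and put $\mu=\sum_J\delta_{t_J}\otimes\mathcal H^1|_{\gamma_J}$.
We use Bernstein's inequality in the following form. If the $Z_J$ are independent, $|Z_J|\le Z_*$ and
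$\sum\E Z_J^2\le\varsigma^2$, then $|\sum(Z_J-\E Z_J)|\la\varsigma+Z_*$ outside an event of probability
$2e^{-L^2}$.

The contribution of one slot to $\theta\mu(\mathcal B_\lambda(\bx))$ is $\lesssim\theta\lambda$. For
$\lambda\ge\theta$, the mean of the sum is $\la F\lambda^5$ by \eqref{h3}. Hence
\begin{equation}\label{morrey}
\theta\mu(\mathcal B_\lambda(\bx))\la F\lambda^5+\theta\lambda\qquad(\theta\le\lambda\le4\sqrt h).
\end{equation}
Next let $Z_J=\ip{I_{\gamma_J}}{\phi_\bx(t_J)}$, where $t-t_J\ge h/2$. Then
\[
|Z_J|\lesssim\theta\int_{\gamma_J}d^{-3}\lesssim\frac{\theta\rho(x)}{t-t_J},\qquad
\E|Z_J|\la F|J|\rho(x).
\]
So $\sum\E Z_J^2\la\theta F\rho(x)^2$. By \eqref{h1}, \eqref{h3} and \eqref{hh}, for $t'\le t-h/2$,
\begin{equation}\label{lln}
\Big|\sum_{t_J\le t'}\Big(\ip{I_{\gamma_J}}{\phi_\bx(t_J)}
-\int_J\ip{f(s)}{\phi_\bx(t_J)}\dd s\Big)\Big|\la K^{-25}\rho(x).
\end{equation}
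With probability at least $1/2$, these bounds hold simultaneously for all dyadic $\lambda$, all partial
sums, and all $\bx$ in a net of mesh $e^{-CL}$, because there are only $e^{CL}$ of them. The sums in
\eqref{lln} have Lipschitz constants at most $e^{CL}$, and $\rho\ge e^{-CL}$. So, with a fine enough
net, \eqref{morrey} holds everywhere, and \eqref{lln} holds for all $\bx$ and $t'\le t-h$. We draw
independent samples from unused auxiliary variables, and keep the first one which satisfies the bounds
on the net.

By \eqref{morrey} and \eqref{hh}, the measure $\theta\mu$ has average density $\la F$ on balls of
radius $\sqrt h$, and it is supported in $D_R$. Covering by such balls and using \eqref{conv}, we
obtain the second bound in \eqref{c2}, as well as
\begin{equation}\label{avg}
\theta\int_{|t-s|\le4h,\ d\ge\sqrt h}d^{-3}\dd\mu\la Fh\rho(x),\qquad
\theta\int_{t-s\ge h}\frac{d^{-3}}{\sqrt{t-s}}\dd\mu\la F\sqrt\tau\rho(x).
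\end{equation}

\subsubsection{The envelope of the recent wakes}
Define
\[
\mathsf k(d)=\theta K^{1/2}\big[(\theta K+d)^{-3}+K^3(\theta K^4+d)^{-3}\big],\qquad
Y(\bx)=\int_{s\le t,\ d\le\sqrt h}\mathsf k(d)\dd\mu(\by).
\]
Then $\mathsf k(d)\lesssim\theta K^{7/2}(\theta+d)^{-3}$. The function $Y$ vanishes outside $D_{4R}$
and at time $\tau$. Let $\mathcal A$ denote the average over $\mathcal B_{\sqrt h}(\bx)$. We claim that
\begin{equation}\label{Y}
Y\la\theta^{-1}K^{-3/2},\qquad \mathcal A(Y^2)\lesssim\varepsilon^2\rho^2,\qquad
\sup_\bx\int_{d\le\sqrt h}d^{-4}Y(\by)\dd\by\la K^{-1/2}.
\end{equation}
Split $Y$ into $\lesssim L$ parts $Y_\lambda$, on which $\theta+d\simeq\lambda$. By \eqref{morrey},
\[
Y_\lambda\la K^{7/2}F\lambda^2+\lambda\mathsf k(\lambda),\qquad
\mathcal AY_\lambda\la K^{7/2}F\lambda^2 .
\]
The bound $\lambda\mathsf k(\lambda)\lesssim\theta^{-1}K^{-3/2}$ gives the first claim. The bound
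$\lambda\mathsf k(\lambda)\lesssim\theta K^{7/2}\lambda^{-2}$ gives
$\mathcal A(Y_\lambda^2)\la K^7(F^2h^2+\theta F)\lesssim K^{-35}$, and hence the second claim. For the
third one, use
\[
\int d(\bx,\by)^{-4}(a+d(\by,\bw))^{-3}\dd\by\lesssim(a+d(\bx,\bw))^{-2},\qquad
\theta\int_{d\le2\sqrt h}(a+d)^{-2}\dd\mu\la Fh^{3/2}+\frac\theta a,
\]
with $a=\theta K$ and $a=\theta K^4$. The latter inequality follows from \eqref{morrey}.

\subsubsection{The linear terms}
The function $\zeta$ starts from $0$, jumps by the wake $W_J$ at $t_J$, and otherwise solves
\[
\partial_t\zeta-\Delta\zeta+\PP\dv(V\odot\zeta+\Sigma)=-\PP f,\qquad
\Sigma=\zeta\otimes\zeta+(c+z)\odot\zeta .
\]
We shall prove that
\begin{equation}\label{boot}
|\zeta|\le Y+\varepsilon\rho .
\end{equation}
Suppose that this holds before time $t$. Then $\|\tilde v\|_\infty\le(\theta K)^{-1}$ before time $t$,
by \eqref{h2} and \eqref{Y}. So Proposition \ref{flight} applies to all earlier flights. We estimate
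the terms in Lemma \ref{rep}.

Consider the slots with $0\le t-t_J<h$. Since $W_J$ is divergence free, $\ip{W_J}{\phi_\bx(t_J)}$ is a
component of $e^{(t-t_J)\Delta}W_J$ at a point. By \eqref{wake1} and \eqref{conv}, it is
$\la K^{-1/4}\int_{\gamma_J}\mathsf k(d)$. By \eqref{avg}, the sum over these slots is
$\la K^{-1/4}(Y+K^{7/2}Fh\rho)$. The force during the last $2h$ units of time contributes
$\la Fh\rho$. Recall that $Fh=K^{-21}$.

For the slots with $t-t_J\ge h$, we first replace $W_J$ by $I_{\gamma_J}$. By \eqref{wake2} with
$\lambda=\sqrt{t-t_J}$, \eqref{avg} and \eqref{h1}, the total error is
$\la A^{1/8}\theta F\sqrt\tau\rho\le A^{-1/8}\rho$. Next we replace $\phi_\bx(s)$ by $\phi_\bx(t_J)$ in
the force term. Here $|\partial_s\phi_\bx|\lesssim(h^{-1}+Fh^{-1/2})d^{-3}$, so the error is
\[
\la\theta^2(h^{-1}+Fh^{-1/2})F\rho\lesssim K^{21}(\theta F)^2\rho\le K^{-79}\rho .
\]
What remains is bounded by \eqref{lln}. Altogether,
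\begin{equation}\label{lin}
\Big|\sum_{t_J\le t}\ip{W_J}{\phi_\bx(t_J)}-\int_0^t\ip f{\phi_\bx}\dd s\Big|
\la K^{-1/4}(Y+\varepsilon\rho)(\bx).
\end{equation}

\subsubsection{The remaining terms}
Put $c_1=\varepsilon+|c|+|z|$. Then $|\Sigma|\lesssim(Y+c_1)Y+c_1\varepsilon\rho$. By \eqref{conv},
\eqref{holder} and \eqref{h2},
\begin{equation}\label{smooth}
\int\big(\|\nabla V\|_\infty d^{-3}+d^{-4}c_1\big)\varepsilon\rho\dd\by\la K^{-1}\varepsilon\rho(x).
\end{equation}
It remains to estimate $\int_{s\le t}(\|\nabla V\|_\infty d^{-3}+d^{-4}(Y+c_1))Y\dd\by$.

On $\{d\le\sqrt h\}$ the integrand is at most $d^{-4}c_2Y$, where
$c_2=Y+c_1+\sqrt h\|\nabla V\|_\infty$. By \eqref{Y} and \eqref{h2},
$\sup_\bx\int_{d\le\sqrt h}d^{-4}c_2\la K^{-1/2}$. For $a\ge0$ we have
\[
d(\bx,\by)^{-4}(a+d(\by,\bw))^{-3}\lesssim(a+d(\bx,\bw))^{-3}\big(d(\bx,\by)^{-4}+d(\by,\bw)^{-4}\big).
\]
Indeed, either $a+d(\by,\bw)\ge\frac12(a+d(\bx,\bw))$, or
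$d(\bx,\by)\ge\frac12(a+d(\bx,\bw))\ge a+d(\by,\bw)$. Insert the definition of $Y$ and apply Fubini's
theorem and \eqref{avg}. This part of the integral is then
\[
\la K^{-1/2}\int_{s\le t,\ d\le2\sqrt h}\mathsf k(d)\dd\mu\la K^{-1/2}(Y+\varepsilon\rho)(\bx).
\]

On $\{d\ge\sqrt h\}$ the kernels are comparable to powers of $\sqrt h+d$, which change by at most a
constant factor on balls of radius $\sqrt h$. So we may replace $Y$ and $(Y+c_1)Y$ by their averages.
By \eqref{Y} and the Cauchy--Schwarz inequality,
\[
\mathcal AY\lesssim\varepsilon\rho,\qquad
\mathcal A((Y+c_1)Y)\lesssim\big(\varepsilon+\|c\|_\infty+(\mathcal A|z|^2)^{1/2}\big)\varepsilon\rho .
\]
Since $\|(\mathcal A|z|^2)^{1/2}\|_p\lesssim\|z\|_p$, this part is bounded as in \eqref{smooth}.

Lemma \ref{rep} and \eqref{lin} now give $|\zeta(\bx)|\le\frac12(Y+\varepsilon\rho)(\bx)$. In
particular the solution continues beyond $t$. The contribution of a short additional time interval to
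the integrals is uniformly small, and $\inf\rho>0$. Hence \eqref{boot} persists beyond $t$, and so it
holds on $[0,\tau]$. The bounds \eqref{c1} and \eqref{c2} follow from \eqref{boot} and \eqref{Y}.
\qed

\subsection{Proof of Proposition \ref{flight}}
If $Q\ge1$, we assume the proposition for the depth $Q-1$. We work in units $r$.

\subsubsection{Choice of parameters}
Let $\theta$ be as in \eqref{child}, and put
\[
\Gamma=K^{1/10},\qquad \Lambda=K^3A,\qquad R=\theta A'=8K^4,\qquad
\mathfrak n=\|z\|_p+\|\Xi\|_p .
\]
Since $\mathfrak n\le r^{5/11-1/1000}$ and $A\le r^{-10/19}$,
\begin{equation}\label{noise}
\Lambda^{3/p}\mathfrak n\le A^{17/22}\mathfrak n\le r^{1/25}.
\end{equation}
For a field $\varphi$ put $\varphi^\natural=e^{\Lambda^{-2}\Delta}\varphi$ and
$[\varphi]=\|\nabla\varphi^\natural\|_\infty+\Lambda\|\varphi-\varphi^\natural\|_\infty$. Duhamel's
formula, \eqref{noise} and \eqref{lip} show that $\bar v$ exists on $[0,T]$, with
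$\|\bar v\|_\infty\le2K^{-1}$, and with $[\bar v]\le1$ for $t\ge1$. We apply no force on $[0,1]$.

Choose $\delta\in[K^{-2}/2,K^{-2}]$ and times $1=t_0<\dots<t_n=T$ with
$\int_{t_k}^{t_{k+1}}(1+U)\dd t=\delta$. Put $\tau_k=t_{k+1}-t_k$, $X_k=X(t_k)$ and
$\omega^k=\omega_1(\cdot-X_k)$. During the $k$th step,
\[
1+U\simeq\delta/\tau_k,\qquad |X-X_k|\le\delta,\qquad |V|+|\nabla V|\lesssim U\omega^k .
\]
We shall often use that, for $a\ge1$,
\begin{equation}\label{sums}
\delta\sum_k\omega_a(\cdot-X_k)\la\int_\gamma\omega_a(\cdot-y)\dd y,\qquad
K^{-2}\omega^k\lesssim K\omega_K(\cdot-X_k)\lesssim E\lesssim K^{-2}.
\end{equation}

Let $\Theta_k=\Gamma\delta\sum_{i<k}\omega_K(\cdot-X_i)$, so that $\Theta_k\la\Gamma E$. We prove by
induction on $k$ that
\begin{equation}\label{ind}
\begin{gathered}
v(t_k)=(\bar v+V+\PP\xi+\psi)(t_k),\qquad \|\xi(t_k)\|_{C^{1/4}}\le e^{CL},\\
|\xi(t_k)|\le e^{t_k/K}\Theta_k+\Gamma\delta\,\omega^k\one_{D_K(X_k)} .
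\end{gathered}
\end{equation}
Here $\psi$ is a continuous solution of \eqref{psi} below on $[1,t_k]$, and it satisfies
\begin{equation}\label{psib}
|\psi|\le\Gamma^2E,\qquad[\psi]\le1 .
\end{equation}
At the time $t_0=1$ we take $\xi=\psi=0$.

\subsubsection{The feedback force}
The force will remove the part of $\xi$ which is close to the ring. Let
$\mathcal D=\partial_t+V\cdot\nabla-\Delta$. Let $\chi$ be a Lipschitz cutoff, equal to $1$ on
$D_K(X_k)$ and supported in $D_{2K}(X_k)$. On the $k$th step let $\xi_1,\xi_2$ solve
$\mathcal D\xi_i=0$, with initial values $(1-\chi)\xi(t_k)$ and $\chi\xi(t_k)$.

We have $\mathcal D(e^{t/K}\Theta_k)\ge-CK^{-1}|V|\Theta_k\ge-K^{-2}U\omega^k$. We also have
$\mathcal D(\delta\frac{t-t_k}{\tau_k}\omega^k)\gtrsim(1+U)\omega^k$. So the sum of these two functions
is a supersolution, and the maximum principle gives
\begin{equation}\label{xi1}
|\xi_1|\le e^{t/K}\Theta_k+\delta\omega^k .
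\end{equation}
For $\xi_2$ we compare with constants and with $\exp(C\int_{t_k}^t(1+U)-\langle x-X_k\rangle)$, where
$\langle x\rangle$ is $|x|$ mollified at scale $1$. This gives
\begin{equation}\label{xi2}
|\xi_2|\la\Gamma K^{-2}\min\big(1,e^{2K-|x-X_k|}\big).
\end{equation}
Let $\beta$ decrease linearly from $1$ to $0$ during the first half of the step, and vanish
afterwards. Put $\xi=\xi_1+\beta\xi_2$. Then $\mathcal D\xi=f_0+f_1$, where
$f_0=\beta'\xi_2\one_{D_{3K}(X_k)}$ and $f_1=\beta'\xi_2-f_0$. By \eqref{xi2},
\begin{equation}\label{f0}
\|f_0\|_\infty\la\Gamma K^{-2}\tau_k^{-1},\qquad \|f_0\|_1\la\Gamma K\tau_k^{-1},\qquad
|f_1|\le(1+U)\omega^k .
\end{equation}
By \eqref{sums}, $|\xi|\la\Gamma E$. By \eqref{schauder}, $\|\xi\|_{C^{1/4}}\le e^{CL}$. Hence
\eqref{leray} gives
\begin{equation}\label{xi}
|\xi|+|\PP\xi|\la\Gamma E .
\end{equation}

Flights cannot create momentum, so $f_0$ needs a smooth counterweight. Let $\chi_1$ be a smooth
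nonincreasing cutoff at scale $K^4$, equal to $1$ on $[0,K^4]$ and to $0$ on $[2K^4,\infty)$. Let
$\mathcal K$ be the convolution with $-\frac3{4\pi}\chi_1'(|x|)|x|^{-4}x\otimes x$, and put
\[
f^k=f_0-\mathcal Kf_0,\qquad a_e(y)=-3\int_0^\infty\chi_1(s)\,e\cdot f_0(y-se)\dd s
\quad(e\in\mathbb S^2).
\]
These functions are supported in $D_{3K^4}(X_k)$, and $|\partial_ea_e|\le6\|f_0\|_\infty$. Integration
by parts in $s$ gives
\[
\int a_e\,\partial_e(e\cdot\phi)\dd y
=3\int e\cdot f_0(x)\Big(e\cdot\phi(x)+\int_0^\infty\chi_1'(s)\,e\cdot\phi(x+se)\dd s\Big)\dd x .
\]
Averaging over $e$, we find
\begin{equation}\label{ray}
f^k=-\dv\fint_{\mathbb S^2}a_e\,e\otimes e\dd e .
\end{equation}
Moreover,
\begin{equation}\label{Kf}
|\mathcal Kf_0|+|\nabla\mathcal Kf_0|\la\Gamma K\tau_k^{-1}\omega_{K^4}(\cdot-X_k).
\end{equation}
Note that $f^k$ is known on the whole step at time $t_k$.

\subsubsection{The reference solution}
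We write the regular solution $b$ with force $f^k$ and $b(t_k)=v(t_k)$ as
\[
b=\bar v+V+w,\qquad w=\PP\xi+\eta+\psi,\qquad \eta(t_k)=0 .
\]
By \eqref{ring}, $\partial_tV-\Delta V+\PP\dv(V\otimes V)=\PP\mathsf g_V$ with
$|\mathsf g_V|\lesssim(1+U)\omega^k$. Since $\xi-\PP\xi$ is a gradient,
\[
\PP(V\cdot\nabla\PP\xi)=\PP\big(V\cdot\nabla\xi+(\nabla V)^T(\xi-\PP\xi)\big),
\]
where $((\nabla V)^T\varphi)_i=\sum_j\partial_iV_j\varphi_j$. Hence $b$ solves \eqref{veq} if
\begin{align}
\partial_t\eta-\Delta\eta+\PP\dv(V\odot\eta+V\odot z)&=-\PP\mathsf g,\label{eta}\\
\partial_t\psi-\Delta\psi+\PP\dv\Sigma&=-\PP\mathcal Kf_0,\label{psi}
\end{align}
where
\begin{align*}
\mathsf g&=\mathsf g_V+f_1+(\nabla V)^T(\xi-\PP\xi)+\PP\xi\cdot\nabla V
+\dv\big(V\odot(\psi+\bar v)^\natural\big),\\
\Sigma&=w\otimes w+(\bar v+z)\odot w+V\odot\big(\psi+\bar v-(\psi+\bar v)^\natural\big).
\end{align*}
This system has a local continuous mild solution, which continues as long as it stays bounded.

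As long as \eqref{psib} holds, we have $|\mathsf g|\lesssim(1+U)\omega^k$. Lemma \ref{rep},
\eqref{conv} and \eqref{holder} give
\[
\|\eta/\omega^k\|_\infty\la\delta+\delta\|\eta/\omega^k\|_\infty
+(\delta/\tau_k)\tau_k^{5/22}\mathfrak n .
\]
The last term is $\lesssim A^{17/22}\mathfrak n$. By \eqref{noise}, \eqref{sums} and \eqref{xi}, we
conclude that
\begin{equation}\label{w}
|\eta|\la\delta\omega^k,\qquad |w|\la\Gamma^2E .
\end{equation}
In particular $|w|\le K^{-1}$. The last term of $\Sigma$ is
$\lesssim A\Lambda^{-1}\omega^k\lesssim K^{-1}E$. So
\[
|\Sigma|\la(K^{-1}+|z|)\Gamma^2E .
\]
The same bound holds on the earlier steps. We apply Duhamel's formula to \eqref{psi}, starting at time
$1$. By \eqref{Kf} and \eqref{sums}, the contribution of $\mathcal Kf_0$ to $|\psi|+|\nabla\psi|$ is
\[
\la\Gamma K\sum_i\omega_{K^4}(\cdot-X_i)\la\Gamma E .
\]
By \eqref{holder}, the contribution of $\Sigma$ to $|\psi|$ is $\la(K^{-1}+\mathfrak n)\Gamma^2E$. By
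\eqref{lip}, its contribution to $[\psi]$ is $\la K^{-1}+\Lambda^{3/p}\mathfrak n$. Thus both bounds in
\eqref{psib} hold with a factor $\frac12$. By continuity, $b$ exists on the whole step, and
\eqref{psib} and \eqref{w} hold there.

\subsubsection{Construction of $v$}
If $Q=0$, we apply the force $f^k$ itself, and put $v=\tilde v=b$ and $\zeta=0$.

If $Q\ge1$, we apply Lemma \ref{volley} to the child scale, with the origin at $(t_k,X_k)$, with
$\tau=\tau_k$ and $F=1/\tau_k$, and with $c=\bar v+w$. Since $F\lesssim K^2A$, we have
$\theta F\lesssim K^{-51}$ and $\theta F\sqrt\tau\lesssim K^{-52}A^{-1/2}$. The sum in \eqref{h2} is
$\lesssim K^{-2}$. As $K'\la K$, conditions \eqref{h1} and \eqref{h2} hold. By \eqref{f0},
$|f^k|\le F$.

In the slot $J$, let the flight be nonempty with probability $\pi(R/2)^2F|J|/\theta$. This is
$\la K^8\theta F$, hence less than $1$. In that case let $e\in\mathbb S^2$ be uniform. Let the midpoint
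of the segment be uniform in the disc of radius $R/2$ around the origin in $e^\perp$. Let $\tilde a$ be
the restriction to the segment of $(c_0F)^{-1}\fint_Ja_e\dd t$. It vanishes at the end points, and it is
$\frac12$-Lipschitz by \eqref{f0}.

The first condition in \eqref{h3} holds by construction. The contribution of $\tilde P_0$ to
$\E\ip{I_{\gamma_J}}\phi$ is invariant under rotations, so we may replace $\phi$ by its average over all
rotations. This average is a smooth, radial and divergence free field on a ball, hence zero. By
\eqref{imp} and \eqref{ray}, the contribution of $\tilde a$ is $\int_J\ip{f^k}\phi\dd t$. This proves
\eqref{h3}. We run the flights given by the lemma. This rule is causal, because $V$ and $f^k$ are known
at time $t_k$.

In both cases $v(t_{k+1})=(b+\zeta)(t_{k+1})$, and \eqref{c1} gives
$|\zeta(t_{k+1})|\lesssim K^{-16}R^3\omega^k\lesssim\delta\omega^k$. We redefine
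\[
\xi(t_{k+1})=(\xi_1+\eta+\zeta)(t_{k+1}).
\]
This gives the first identity in \eqref{ind}, since $\eta$ and $\zeta$ are divergence free and
$\beta(t_{k+1})=0$. By \eqref{xi1} and \eqref{w},
\[
|\xi(t_{k+1})|\le e^{t_{k+1}/K}\Theta_k+L^C\delta\omega^k .
\]
Outside $D_K(X_{k+1})$ we have $\omega^k\lesssim\omega_K(\cdot-X_k)$, and inside we have
$\omega^k\simeq\omega^{k+1}$. So the pointwise bound in \eqref{ind} holds for $k+1$. There are no jumps
in the last quarter of the step. Applying \eqref{schauder} there, we bound the $C^{1/4}$ norm by
$e^{CL}$ using only supremum bounds, so $C$ does not depend on $k$. This completes the induction.

\subsubsection{Proof of \eqref{wake1} and \eqref{size}}
At time $T$ we have $V=0$. So $W=\PP\xi+\psi$, and $|W|\la\Gamma^2E$, which gives \eqref{wake1}.

At all times $\tilde v-\bar v=V+w+\zeta$. By \eqref{w} and \eqref{c1}, its $L^m$ norm is at most
$K^CA\le A^2$ for every $m$. During a child flight, $\tilde v$ is the unforced solution of that flight.
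So the first bound in \eqref{size} follows by scaling and induction. For $Q=0$ the second bound follows
from \eqref{ray}, since $|a_e|\lesssim K^4/\tau_k$ on a ball of radius $R$. For $Q\ge1$ it is inherited
from the children. When no child flight is in progress, $v=\tilde v$ and
$\|\tilde v\|_\infty\le\theta^{-1}$. This gives the last assertion of the proposition.

\subsubsection{Proof of \eqref{wake2}}
Put $\mathcal I=\lambda^{-1}\int_\gamma\omega_\lambda(y-x)\dd y$ and $w'=w+\zeta$. We test the equation
for $\tilde v-\bar v=V+w'$ with $\phi$. This gives
\[
\ip W\phi=\sum_J\ip{W_J}\phi+\int_1^T\ip{V\otimes V}{\nabla\phi}\dd t+\mathcal R,
\]
where the sum runs over the slots of all steps. For $Q=0$ it is replaced by $\int\ip f\phi\dd t$. The
remainder satisfies
\[
|\mathcal R|\lesssim\lambda^{-1}\int_1^T\!\!\int(|V|+|w'|)(1+|z|+|w'|)\,\omega_\lambda(y-x)\dd y\dd t .
\]
Consider the root mean square over the $k$th step and a unit ball $D_1(y)$. For the second factor it is
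$\lesssim1$, by \eqref{c2} and \eqref{noise}. For the first factor it is
$\la\delta\tau_k^{-1}\omega^k(y)+\Gamma^2E(y)$. The Cauchy--Schwarz inequality, \eqref{conv} and
\eqref{sums} give $|\mathcal R|\le K^C\mathcal I$.

Next we use \eqref{ring}, the equalities $V(1)=V(T)=0$, and $\dot U\dd t=P'(s)\dd s$. We get
\[
\int_1^T\ip{V\otimes V}{\nabla\phi}\dd t
=-\int_0^AP'(s)\ip{g_e(\cdot-x_0-se)e}\phi\dd s+O(Ar^3\lambda\mathcal I)
=\ip{I_\gamma}\phi+O(\mathcal I).
\]
Here we used $\lambda\le1/r$, and that $|P'|$ has bounded integral over unit intervals.

Finally, \eqref{imp} and \eqref{wake2} for the children give
$|\ip{W_J}\phi|\lesssim R\theta\lambda^{-1}\int_{\gamma_J}\omega_\lambda(y-x)\dd y$. By \eqref{c2}, the
slots of the $k$th step contribute at most $K^C\lambda^{-1}\omega_\lambda(X_k-x)$. For $Q=0$ the same
bound follows from \eqref{ray}. Summing with \eqref{sums}, we obtain
$|\ip{W-I_\gamma}\phi|\le K^C\mathcal I\le A^{1/8}\mathcal I$. \qed

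\section{Stationary solutions to the stochastic Navier--Stokes system}\label{s4}

Let $u^Q$ be given by Theorem \ref{global}, and extend it by $u^Q(0)$ to negative times. Let
$\mathfrak m_Q$ be the average of the laws of $S_t(u^Q,B)$ over $t\in[Q,2Q]$.

\begin{theorem}\label{stat}
A subsequence of $(\mathfrak m_Q)$ converges weakly on $\mathcal T$ to a stationary solution
$\mathfrak m$ which satisfies \eqref{crit}. Almost every ergodic component of $\mathfrak m$ belongs to
$\mathcal E$.
\end{theorem}

\begin{proof}
Let $t\ge1$ and $m=3/(1+\alpha)$. Duhamel's formula on $[t-1,t]$ and Bernstein's inequalities give
\[
\|\Delta_j(u^Q-z_1)(t)\|_2\lesssim2^{-j}\|(u^Q-z_1)(t-1)\|_2
+2^{-j/2+2\alpha j}\sup_{[t-1,t]}\big(\|u^Q\|_m^2+\|\mathsf R^Q\|_{m/2}\big).
\]
For $j\ge1$ take $\alpha=\frac12j^{\kappa-1}$. By \eqref{unif}, the right hand side is at most
$2^{-j/2}\exp(C_\kappa j^\kappa)$ times a random variable with all moments. The same holds for
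$\Delta_jz_1$. As $\kappa>1/2$ is arbitrary, \eqref{crit} holds for $u^Q(t+\cdot)$, uniformly in $Q$
and $t\ge1$.

In particular $u^Q$ is locally bounded in $H^\vartheta$ for every $\vartheta<1/2$. The equation then
shows that $\|\partial_t\Delta_j(u^Q-B)\|_2$ is at most $2^{(2-\vartheta)j}$ times a random variable
with all moments. To estimate $u^Q(t)-u^Q(s)$, use this bound when $4^j|t-s|\le1$, and the
$H^\vartheta$ bound otherwise. Together with the H\"older continuity of $B$, this bounds all moments of
the $C^{\vartheta/2}([t,t+1];L^2)$ norm uniformly.

Hence $(\mathfrak m_Q)$ is tight. Any limit $\mathfrak m$ is shift invariant, and it satisfies
\eqref{crit} by Fatou's lemma. It is carried by solutions of \eqref{ns}, because
$\E\|\mathsf R^Q(t)\|_1\to0$ uniformly in $t$, and the nonlinearity is continuous on $C(\R;L^2)$. The
condition on $B$ says that the increments after time $t$ have the Wiener law and are independent of
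$\mathcal F_t$. It can be tested with bounded continuous functions, so it is preserved under averaging
and weak limits.

The ergodic components of $\mathfrak m$ are its conditional laws given the invariant $\sigma$-field
$\mathcal J$. Almost all of them are carried by solutions and satisfy \eqref{crit}. It remains to check
the condition on $B$. Let $\Psi_1$ be bounded and $\mathcal F_0$-measurable. Let $\Psi_2$ be a bounded
function of the increments of $B$ on $[0,n]$, with mean zero. Put $\Psi=\Psi_1\Psi_2$. Then
$\E[\Psi\cdot\Psi\circ S_t]=0$ for $t\ge n$. So the ergodic averages of $\Psi$ tend to zero in $L^2$,
that is, $\E[\Psi|\mathcal J]=0$. A countable determining family of pairs $(\Psi_1,\Psi_2)$, together
with shift invariance, gives the condition on $B$ for almost every component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assertion (3) follows from \eqref{crit} and the equation, by the argument in the second paragraph of
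the previous proof, and by interpolation.

For (2), choose a smooth $v_*\in L^2_\sigma$, independent of time, with
$\|v_*+\E z(0)-\bar u\|_1\le\epsilon$. The process $z$ is a shift equivariant function of the increments
of $B$, hence ergodic. So there is an integer $n$ with $\E\|\fint_0^nz-\E z(0)\|_1\le\epsilon$. By
\eqref{track} and Fatou's lemma,
\[
\int\Big\|\fint_0^nu\dd t-\bar u\Big\|_1\dd\mathfrak m\le3\epsilon .
\]
The same inequality holds for a set of ergodic components of positive measure. For these, Jensen's
inequality gives $\|\E u(0)-\bar u\|_1\le3\epsilon$.

For (1), fix a smooth $\varphi\in L^2_\sigma$ with $\|\varphi\|_2=1$. For $\varsigma>0$ put
\[
\Psi_n(u)=\Big|\fint_0^ne^{-i\varsigma t}\ip{u(t)}\varphi\dd t\Big| .
\]
For a square integrable stationary process, $\E\Psi_n\to0$ unless $\varsigma$ is one of the countably
many atoms of the spectral measure of $\ip u\varphi$. Suppose that $\mathcal E$ is countable. Then we
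can choose $\varsigma$ such that $\E\Psi_n\to0$ for $z$ and for every element of $\mathcal E$.

Take $v_*(t)=\cos(\varsigma t)\varphi$ and $\epsilon=1/(4\|\varphi\|_\infty)$ in Theorem \ref{global}.
By Theorem \ref{stat} and dominated convergence, $\int\Psi_n\dd\mathfrak m\to0$. On the other hand,
$\Psi_n(v_*(t+\cdot))\to\frac12$ uniformly in $t$. So \eqref{track} and uniform integrability give
$\liminf_n\int\Psi_n\dd\mathfrak m\ge\frac14$. This is a contradiction.
\end{proof}

\section{Stationary solutions at the critical regularity}\label{s5}

\begin{proof}[Proof of Theorem \ref{rigid}]
We first argue pathwise on an interval $[0,t]$, following the method of \cite{Mo}. Since
$u\in C([0,t];L^3)$, we can write $u=u'+u''$, where $u''$ is bounded and $\|u'\|_3$ is as small as we
wish. The field $v=u-z_1$ satisfies $v=v'+\mathcal Mv$, where
\[
\mathcal Mv(s)=-\int_0^se^{(s-s')\Delta}\PP\dv(u'\otimes v)\dd s' .
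\]
Here $v'$ solves the Stokes system with initial value $v(0)\in L^2$ and with stress
$u\otimes z_1+u''\otimes v\in L^2_tL^2$. Thus $v'\in L^2_tH^1$.

By maximal regularity and the embeddings $W^{1,3/2}\subset L^3$ and $H^1\subset L^6$, the operator
$\mathcal M$ has norm less than $1$ on both $L^2_tL^3$ and $L^2_tH^1$. Hence
$v=\sum_n\mathcal M^nv'\in L^2_tH^1$. It follows that $u\in L^2_tH^1$ and $u\otimes u\in L^2_tL^2$.

It\^o's formula \cite[Theorem 4.2.5]{PR} now applies and gives
\[
\mathrm d\|u\|_2^2+2\|\nabla u\|_2^2\dd t=\Tr(GG^*)\dd t+2\ip u{\mathrm dB}.
\]
By Poincar\'e's inequality and localization,
$\E[\|u(t)\|_2^2\,|\,\mathcal F_0]\le e^{-2t}\|u(0)\|_2^2+\frac12\Tr(GG^*)$. Stationarity and Jensen's
inequality give
\[
\E\min(n,\|u(0)\|_2^2)\le\E\min\big(n,e^{-2t}\|u(0)\|_2^2+\tfrac12\Tr(GG^*)\big).
\]
Let $t\to\infty$ and then $n\to\infty$. The case of general $\nu$ follows by scaling.
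\end{proof}

\appendix

\section{The vortex ring}\label{sA}

We use the rings of de Valeriola and Van Schaftingen \cite[Theorem 1]{dVVS}, with the exponent $4$ in
their semilinear problem. Such a ring is a steady axisymmetric Euler flow without swirl on $\R^3$, which
tends to a nonzero axial vector at infinity. Its azimuthal vorticity is a constant multiple of
$\varrho\Psi_+^4$, where $\varrho$ is the distance to the axis and $\Psi$ is the Stokes stream function.
For a thin ring the vorticity has compact support away from the axis. By elliptic regularity it is of
class $C^3$.

After scaling, this flow is $H-e_3$, where $H\to0$ at infinity and the vorticity is supported in $D_1$.
Let $g$ be the integral of the azimuthal vorticity over $(\varrho,\infty)$, at fixed $x_3$. Then
$g\in C^3_c(D_1)$ and $\operatorname{curl}(ge_3)=\operatorname{curl}H$. So $H=\PP(ge_3)$ on $\R^3$. Since
the vorticity has one sign, $c_0=\int g\neq0$. The field $\operatorname{curl}H\times(H-e_3)$ is the
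gradient of a multiple of $\Psi_+^5$, which has compact support.

Let $g_e$ be $g$ rotated to the axis $e$. On $r^{-1}\T^3$ put $H_e=\PP(g_ee)$. Then
$|H_e|+|\nabla H_e|\lesssim\omega_1$. On $D_1$, the periodic Green function differs from the Newtonian one
by a function whose second derivatives are $O(r^3)$. So $H_e$ differs there from the rotated field $H$ by
$O(r^3)$. Therefore
\[
\PP\big((H_e-e)\cdot\nabla H_e\big)=\PP\big(\operatorname{curl}H_e\times(H_e-e)\big)
=\PP\big(O(r^3)\one_{D_1}\big).
\]
For $V=UH_e(\cdot-X)$ with $\dot X=Ue$, we obtain
\begin{equation}\label{ring}
\begin{aligned}
\partial_tV+\PP\dv(V\otimes V)&=\PP\big(\dot Ug_e(\cdot-X)e+O(U^2r^3)\one_{D_1(X)}\big),\\
\Delta V&=U\PP\big(\Delta g_e(\cdot-X)e\big).
\end{aligned}
\end{equation}

\section{Kernel estimates}\label{sB}

We work on $r_0^{-1}\T^3$, where $\log(1/r_0)\le L$. All time intervals have length at most
$\min(L^2,r_0^{-2})$. The kernel $\mathcal O(t)$ of $e^{t\Delta}\PP$ satisfies the classical bounds
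\[
|\nabla^j\mathcal O(t,x)|\lesssim(\sqrt t+|x|)^{-3-j},\qquad j\le3 .
\]
For $a\le b$ we have $\omega_a(x-y)\omega_b(y)\lesssim\omega_b(x)(\omega_a(x-y)+\omega_b(y))$. Hence
\begin{equation}\label{conv}
\omega_a*\omega_b\lesssim\log\big(2+(r_0a)^{-1}\big)\,\omega_b\quad(a\le b),\qquad
e^{t\Delta}\omega_b\la\omega_{b+\sqrt t}\quad(b\ge e^{-CL}).
\end{equation}
When $a=\sqrt s$, the integral of the logarithm over a time interval of length $\tau\ge e^{-CL}$ is
$\la\tau$.

For $a\ge1$ and $q\in\{p,\infty\}$,
\begin{equation}\label{holder}
\int(\lambda+|x-y|)^{-4}|\varphi(y)|\,\omega_a(y)\dd y\la\min(\lambda,1)^{-1-3/q}\|\varphi\|_q\,\omega_a(x).
\end{equation}
Indeed, on $\{|x-y|\le\frac12(a+|x|)\}$ we have $\omega_a(y)\simeq\omega_a(x)$. On the complement the
kernel is $\lesssim\omega_a(x)$. On both sets we apply H\"older's inequality.

Let $\varphi$ solve the heat equation on $[t_0,t]$ with source $\dv\Sigma+\mathsf g$, with or without
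$\PP$. Suppose that $t-t_0\le1$ and $\|\Sigma\|_p+\|\mathsf g\|_p\le e^{CL}$. Since $\frac14<1-\frac3p$,
Duhamel's formula gives
\begin{equation}\label{schauder}
\|\varphi(t)\|_{C^{1/4}}\lesssim e^{CL}
+\min\big(\|\varphi(t_0)\|_{C^{1/4}},\,(t-t_0)^{-1/8}\|\varphi(t_0)\|_\infty\big).
\end{equation}
With $E$ as in \eqref{wake1},
\begin{equation}\label{leray}
|\varphi|\le E,\quad\|\varphi\|_{C^{1/4}}\le e^{CL}\qquad\Longrightarrow\qquad|\PP\varphi|\la E .
\end{equation}
To see this, note that $|\PP\varphi-e^{s\Delta}\PP\varphi|\le e^{CL}s^{1/10}$ and $E\ge e^{-CL}$. Take
$s=e^{-C'L}$ with $C'$ large, and apply \eqref{conv}.

For the seminorm $[\cdot]$ of Section \ref{s3} and $q\in\{p,\infty\}$,
\begin{equation}\label{lip}
\Big[\int_0^te^{(t-s)\Delta}\PP\dv\Sigma\dd s\Big]\la\Lambda^{3/q}\|\Sigma\|_q .
\end{equation}
This follows by integrating in $s$ the two bounds
\[
(s+\Lambda^{-2})^{-1-3/(2q)}\qquad\text{and}\qquad
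\Lambda\min\big(1,\Lambda^{-2}s^{-1}\big)s^{-1/2-3/(2q)}
\]
for the $L^q\to L^\infty$ norms of the two operators involved.

The last lemma removes the transport term by centring the kernel on a particle path.

\begin{lemma}\label{rep}
Let $\tau\le1$, and let $V\in C([0,\tau];C^1)$ be divergence free with $\tau\|\nabla V\|_\infty\le1$. Let
$\Phi_t$ be its flow. For $\bx=(t,x)$, $\by=(s,y)$ and a coordinate vector $\mathrm e$, put
\[
d(\bx,\by)=|t-s|^{1/2}+|\Phi_t^{-1}x-\Phi_s^{-1}y|,\qquad
\phi_\bx(s,y)=\mathcal O(t-s,y-\Phi_s\Phi_t^{-1}x)\,\mathrm e .
\]
Let $\zeta$ be bounded and divergence free, with $\zeta(0)=0$. Suppose that it has finitely many jumps
$W_J$ at times $t_J$, and that otherwise it is a continuous solution of
\[
\partial_t\zeta-\Delta\zeta+\PP\dv(V\odot\zeta+\Sigma)=\PP\mathsf g,
\]
where $\mathsf g$ is bounded and $\|\Sigma\|_p<\infty$. Then
\[
\Big|\mathrm e\cdot\zeta(\bx)-\sum_{t_J\le t}\ip{W_J}{\phi_\bx(t_J)}-\int_0^t\ip{\mathsf g}{\phi_\bx}\dd s\Big|
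\lesssim\int_{s\le t}\big(\|\nabla V\|_\infty d^{-3}|\zeta|+d^{-4}|\Sigma|\big)\dd\by .
\]
If $t_J=t$, the corresponding term is understood as $\mathrm e\cdot W_J(x)$.
\end{lemma}

\begin{proof}
Put $x(s)=\Phi_s\Phi_t^{-1}x$. The maps $\Phi_s$ preserve volume and are uniformly bi-Lipschitz. So
$d\simeq\sqrt{t-s}+|y-x(s)|$ and $|\nabla^j\phi_\bx|\lesssim d^{-3-j}$. The field $\phi_\bx$ is divergence
free, and it solves $\partial_s\phi_\bx+\Delta\phi_\bx+V(s,x(s))\cdot\nabla\phi_\bx=0$. Between jumps we
therefore have
\[
\frac{\mathrm d}{\mathrm ds}\ip\zeta{\phi_\bx}
=\ip\zeta{(V-V(s,x(s)))\cdot\nabla\phi_\bx}-\ip{\zeta\cdot\nabla V}{\phi_\bx}
+\ip\Sigma{\nabla\phi_\bx}+\ip{\mathsf g}{\phi_\bx}.
\]
The first two terms are $\lesssim\|\nabla V\|_\infty\int d^{-3}|\zeta|\dd y$. As $s\uparrow t$, we have
$\ip\zeta{\phi_\bx}\to\mathrm e\cdot\zeta(t-,x)$. Integration in $s$ gives the claim.
\end{proof}

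\begin{thebibliography}{HQSZ26}

\bibitem[Bo79]{Bo} M. E. Bogovski\u\i, Solution of the first boundary value problem for the equation of
continuity of an incompressible medium, Soviet Math. Dokl. 20 (1979).

\bibitem[BCK24]{BCK} E. Bru\`e, M. Colombo, A. Kumar, Flexibility of two-dimensional Euler flows with
integrable vorticity, arXiv:2408.07934.

\bibitem[BV19]{BV} T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes
equation, Ann. of Math. 189 (2019).

\bibitem[CIJP26]{CIJP} M. Cadiot, A. Ionescu, H. Jia, S. Palasek, On the non-uniqueness of solutions of
the axi-symmetric swirl-free Navier--Stokes equations, II, arXiv:2611.27984.

\bibitem[CL22]{CL} A. Cheskidov, X. Luo, Sharp nonuniqueness for the Navier--Stokes equations, Invent.
Math. 229 (2022).

\bibitem[CP25]{CP} M. P. Coiculescu, S. Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes
equations from critical data, arXiv:2503.14699.

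\bibitem[DD03]{DD} G. Da Prato, A. Debussche, Ergodicity for the 3D stochastic Navier--Stokes equations,
J. Math. Pures Appl. 82 (2003).

\bibitem[DZ92]{DZ} G. Da Prato, J. Zabczyk, Stochastic Equations in Infinite Dimensions, Cambridge
University Press, 1992.

\bibitem[dVVS13]{dVVS} S. de Valeriola, J. Van Schaftingen, Desingularization of vortex rings and shallow
water vortices by a semilinear elliptic problem, Arch. Ration. Mech. Anal. 210 (2013), arXiv:1209.3988.

\bibitem[FG95]{FG} F. Flandoli, D. Gatarek, Martingale and stationary solutions for stochastic
Navier--Stokes equations, Probab. Theory Related Fields 102 (1995).

\bibitem[FR08]{FR} F. Flandoli, M. Romito, Markov selections for the 3D stochastic Navier--Stokes
equations, Probab. Theory Related Fields 140 (2008).

\bibitem[HZZ22]{HZZ} M. Hofmanov\'a, R. Zhu, X. Zhu, Non-unique ergodicity for deterministic and stochastic
3D Navier--Stokes and Euler equations, arXiv:2208.08290.

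\bibitem[HQSZ26]{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, A viscous cascade construction of nonunique
Leray--Hopf solutions to the unforced 3D Navier--Stokes equations, arXiv:2611.06117.

\bibitem[HWY25]{HWY} T. Y. Hou, Y. Wang, C. Yang, Nonuniqueness of Leray--Hopf solutions to the unforced
incompressible 3D Navier--Stokes equation, arXiv:2509.25116.

\bibitem[KK24]{KK} K. Kinra, U. Koley, Non-uniqueness of H\"older continuous solutions for stochastic Euler
and hypodissipative Navier--Stokes equations, arXiv:2407.20270.

\bibitem[LM01]{LM} P.-L. Lions, N. Masmoudi, Uniqueness of mild solutions of the Navier--Stokes system in
$L^N$, Comm. Partial Differential Equations 26 (2001).

\bibitem[LLZ25]{LLZ} H. L\"u, L. L\"u, R. Zhu, A proof of Onsager's conjecture for the stochastic 3D Euler
equations, arXiv:2505.06915.

\bibitem[LZ24]{LZ} L. L\"u, R. Zhu, Stationary solutions to stochastic 3D Euler equations in H\"older space,
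arXiv:2401.09894.

\bibitem[MZ25]{MZ} C. Miao, Z. Zhao, Nonuniqueness analysis on the Navier--Stokes equation in $C_tL^q$ space,
arXiv:2501.09698.

\bibitem[Mo99]{Mo} S. Monniaux, Uniqueness of mild solutions of the Navier--Stokes equation and maximal
$L^p$-regularity, C. R. Acad. Sci. Paris S\'er. I 328 (1999).

\bibitem[NW26]{NW} Q.-H. Nguyen, Z. Wang, Flexibility for the three-dimensional Navier--Stokes equations via
moving Hill vortices, arXiv:2608.20068.

\bibitem[Os89]{Os} V. I. Oseledets, On a new way of writing the Navier--Stokes equation. The Hamiltonian
formalism, Russian Math. Surveys 44 (1989).

\bibitem[Pi81]{Pi} G. Pisier, Remarques sur un r\'esultat non publi\'e de B. Maurey, S\'eminaire d'analyse
fonctionnelle 1980--1981, \'Ecole Polytechnique.

\bibitem[PR07]{PR} C. Pr\'ev\^ot, M. R\"ockner, A Concise Course on Stochastic Partial Differential Equations,
Lecture Notes in Math. 1905, Springer, 2007.

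\bibitem[Zh97]{Zh} Q. S. Zhang, Gaussian bounds for the fundamental solutions of
$\nabla(A\nabla u)+B\nabla u-u_t=0$, Manuscripta Math. 93 (1997).

\end{thebibliography}

\end{document}
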